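\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Remark}[Proposition]{Remark}
\numberwithin{equation}{section}
\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\Re{\mathrm{Re}\,}
\def\Im{\mathrm{Im}\,}

\begin{document}

\title[Complex singularities of Euler flows]{Complex singularities of Euler flows and divergence of the small time Navier--Stokes series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the problem
$$v_t-\nu\Delta v=-\mathcal P[v\cdot\nabla v],\qquad v(x,0)=v_0(x),\qquad x\in\TT^d,$$
for a real trigonometric polynomial $v_0$ of mean zero and largest wavenumber $K$. Computations have long indicated that the Euler flow ($\nu=0$), although entire at $t=0$, acquires singularities at complex $x$.

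We prove this for \emph{every} nonstationary $v_0$ in two dimensions. The width $\delta(t)$ of the analyticity strip is finite for all $t$ outside a set of capacity zero, the Taylor series in $t$ has a finite radius of convergence, and
$$\delta(t)\sim K^{-1}\log(1/|t|)$$
as $t\to0$ outside a set of finite logarithmic measure. In three dimensions we give an explicit criterion, which yields the same conclusions for the Taylor--Green and Kida--Pelz flows.

For all these data we also show that the small time Navier--Stokes series has radius of convergence zero, except possibly for a set of viscosities of capacity zero.
\end{abstract}

\maketitle

\section{Introduction and main results}

Our subject is the initial value problem
\begin{equation}\label{ns}
v_t-\nu\Delta v=-\mathcal P[v\cdot\nabla v],\qquad v(x,0)=v_0(x),\qquad x\in\TT^d=(\RR/2\pi\ZZ)^d .
\end{equation}
Here $d=2$ or $3$, $\nu\ge0$, and $\mathcal P$ projects onto divergence free fields. The datum is a real, divergence free trigonometric polynomial of mean zero,
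$$v_0(x)=\sum_{k\in S}\hat v_0(k)e^{ik\cdot x},\qquad \hat v_0(k)\ne0\ \text{ for }k\in S.$$
We write $\Pi$ for the convex hull of $S$, and $K=\max_{k\in S}|k|$. The coefficients of the formal solution $\sum_m v_m(x)t^m$ are given by
\begin{equation}\label{rec}
(m+1)v_{m+1}=\nu\Delta v_m-\sum_{i+j=m}\mathcal P[v_i\cdot\nabla v_j].
\end{equation}

\begin{Definition}
Let $\|f\|=\sum_k|\hat f(k)|$, and let $\rho(\nu)$ be the radius of convergence of $\sum_m\|v_m\|t^m$. For $\nu=0$, let $I\subset\RR$ be the maximal interval of existence of the smooth solution, so that $I=\RR$ if $d=2$. For $t\in I$ put
$$\delta(t)=\liminf_{|k|\to\infty}\frac{1}{|k|}\log\frac1{|\hat v(k,t)|}.$$
\end{Definition}

Since $v_m$ has degree at most $(m+1)K$, every Sobolev norm gives the same $\rho(\nu)$. The number $\delta(t)$ is the width of the largest strip $|\Im x|<\delta$ in which $v(\cdot,t)$ is holomorphic. Thus $\delta(0)=\infty$, and $\delta(t)<\infty$ means that the flow has a complex singularity at time $t$.

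The series \eqref{rec} goes back to Taylor and Green \cite{TG}. For $\nu>0$, Costin and Tanveer \cite{CT} proved that it is Borel summable for analytic data in $\RR^3$; see \cite{CLT1,CLT2} for the periodic problem. These results bound $v_m$ from above. For $\nu=0$ it is likewise known that $\delta(t)>0$ on $I$ \cite{BBZ,BB,LO}. Bounds in the opposite direction are needed to show that singularities are really present.

There is much numerical evidence for such bounds. The inviscid Taylor--Green series appears to have a finite radius of convergence \cite{MOF,BMONMF}. The analyticity strip method \cite{SSF}, a standard numerical test for blow-up, consists in measuring a finite $\delta(t)$. Frisch, Matsumoto and Bec \cite{FMB} derived the law $\delta(t)\propto\log(1/t)$ by formal asymptotics. For the stream function $\cos x_1+\cos2x_2$ it has been observed over eight decades \cite{MBF}, and the singularities have been computed to high precision \cite{PMFB,Pauls}. See also the introduction of \cite{BFPRT}.

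The rigorous results known to us address other questions. Real Euler flows that remain supported on finitely many modes are stationary \cite{EHS,KY}. Certain stationary flows have singular Lagrangian maps \cite{PM}, which produce singular passive scalars and thereby special three-dimensional examples. Singularities that are present initially are followed in \cite{TS}, and blow-up of complex valued Navier--Stokes solutions is the subject of \cite{LS}. Recently a finite strip was obtained from trigonometric polynomial data for a quasi-geostrophic model projected onto a sparse set of frequencies \cite{CLNZ}.

Our aim is to prove that the singularities exist, for prescribed data. A set is called \emph{polar} if it has logarithmic capacity zero. Polar sets have Hausdorff dimension zero.

\begin{Theorem}\label{T1}
Let $d=2$ and $\nu=0$. If $S$ lies on a line through the origin or on a circle centered at the origin, then $v$ is stationary. In every other case:
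\begin{enumerate}
\item[(i)] $0<\rho(0)<\infty$;
\item[(ii)] $\delta(t)<\infty$ for all $t\in I$ outside a polar set;
\item[(iii)] there is a set $\mathcal E\subset(-1,1)$ with $\int_{\mathcal E}dt/|t|<\infty$ such that
$$\lim_{t\to0,\ t\notin\mathcal E}\ \frac{\delta(t)}{\log(1/|t|)}=\frac1K .$$
\end{enumerate}
\end{Theorem}

For an edge $E$ of $\Pi$, let $v_E$ be the part of $v_0$ with frequencies on $E$. It is a complex vector field.

\begin{Theorem}\label{T2}
Let $d=3$ and $\nu=0$. Suppose that $\Pi$ has an edge $E=[p,q]$ with
\begin{equation}\label{active}
\hat v_0(p)\cdot q\ne0,\qquad \hat v_0(q)\cdot p\neq0,\qquad \mathcal P[v_E\cdot\nabla v_E]\ne0 .
\end{equation}
Then (i) and (ii) hold. Moreover, as $t\to0$ outside a set $\mathcal E$ as in (iii), all limit points of $\delta(t)/\log(1/|t|)$ lie between $1/K$ and $1/\min(|p|,|q|)$.

In particular, (i)--(iii) hold for the Taylor--Green vortex
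$$v_0=(\sin x_1\cos x_2\cos x_3,\ -\cos x_1\sin x_2\cos x_3,\ 0),$$
for which $K=\sqrt3$ and $\rho(0)\le4$. They also hold, with $K=\sqrt{11}$, for the Kida--Pelz flow, whose components are $\sin x_1(\cos3x_2\cos x_3-\cos x_2\cos3x_3)$ and its cyclic permutations.
\end{Theorem}

\begin{Remark}
For a given $S$ not contained in a line, \eqref{active} can fail only on a proper algebraic set of amplitudes. Some condition is needed in three dimensions, because the nonstationary flow $(\sin x_2,0,\sin(x_1-t\sin x_2))$ is entire. We do not claim that \eqref{active} is necessary.
\end{Remark}

\begin{Theorem}\label{T3}
Let $v_0$ be as in the second alternative of Theorem \ref{T1}, or as in Theorem \ref{T2}. Then $\rho(\nu)<\infty$ for every $\nu>0$, and $\rho(\nu)=0$ for all $\nu>0$ outside a polar set.
\end{Theorem}

\begin{Remark}
Thus the series of Taylor and Green diverges for all Reynolds numbers outside a polar set, and a summation method such as that of \cite{CT} is required. We do not know whether the exceptional sets in these theorems contain any point other than $0$. The theorems say nothing about the local form of the singularities, or about blow-up in the real domain.
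\end{Remark}

Section \ref{S2} reduces Theorems \ref{T1} and \ref{T2} to lower bounds on the outermost Fourier coefficients of $v_m$. The main step is the proof of these bounds in \S\ref{S3}. A degenerate case, where the problem becomes linear, is treated in \S\ref{S4}.

\section{Formulation in terms of the outermost Fourier coefficients}\label{S2}

\begin{Lemma}\label{upper}
If $\nu=0$, then $\|v_m\|\le\|v_0\|(4K\|v_0\|)^m$. Hence $\rho(0)>0$, and
$$\delta(t)\ge K^{-1}\log\frac1{4K\|v_0\|\,|t|}.$$
\end{Lemma}

\begin{proof}
We have $\|\mathcal P[v_i\cdot\nabla v_j]\|\le(j+1)K\|v_i\|\|v_j\|$. So $\|v_{m+1}\|\le K\sum_{i+j=m}\|v_i\|\|v_j\|$, and the first bound follows by comparison with the Catalan numbers. For the second, use
$\sum_ke^{b|k|}|\hat v(k,t)|\le\sum_me^{b(m+1)K}\|v_m\||t|^m$ for $b\ge0$.
\end{proof}

\begin{Definition}
Let $\kappa>0$. We say that $(L_\kappa)$ holds if, for $\nu=0$, there are $c>0$, $m_j\to\infty$ and $k_j\in\ZZ^d$ such that
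$$\hat v_m(k_j)=0\ \text{ for }m<m_j,\qquad|\hat v_{m_j}(k_j)|\ge c^{m_j},\qquad|k_j|\ge\kappa m_j .$$
\end{Definition}

To pass from $(L_\kappa)$ to nonzero times we use subharmonicity, in the manner of Hartogs and Lelong \cite{Lelong}.

\begin{Proposition}\label{transfer}
Let $\kappa_0>0$, and suppose that $(L_\kappa)$ holds for all $\kappa<\kappa_0$. Then (i) and (ii) hold. Moreover, $\limsup\delta(t)/\log(1/|t|)\le1/\kappa_0$ as $t\to0$ outside a set $\mathcal E$ with $\int_{\mathcal E}dt/|t|<\infty$.
\end{Proposition}

\begin{proof}
Clearly $\rho(0)\le1/c$. Since $\delta>0$ on $I$, the abstract Cauchy--Kowalevski theorem \cite{Nishida} shows that $t\mapsto v(\cdot,t)\in L^2$ is holomorphic in a connected complex neighborhood of $I$. There the functions
$$h_j(t)=m_j^{-1}\log|t^{-m_j}\hat v(k_j,t)|$$
are subharmonic. They are locally bounded above, uniformly in $j$; near $0$ this follows from the maximum principle. By the Brelot--Cartan theorem \cite[\S3.4]{Ransford}, $h=\limsup h_j$ agrees outside a polar set with a subharmonic function $h^*\ge h$. Since $h^*(0)\ge\log c$, the set where $h=-\infty$ is polar. At any other $t\in I\setminus\{0\}$ we have $0<\limsup|\hat v(k_j,t)|^{1/m_j}=|t|e^{h(t)}\le1$, and therefore
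\begin{equation}\label{dh}
\delta(t)\le\kappa^{-1}\big(\log(1/|t|)-h(t)\big).
\end{equation}
This proves (ii).

The Riesz decomposition of $h^*$ near $0$ \cite[\S3.7]{Ransford} gives a finite measure $\mu$ such that, as $t\to0$,
$$h^*(t)-h^*(0)=\int\log|1-t/\zeta|\,d\mu(\zeta)+o(1)\ge-\Phi(t)+o(1),$$
where $\Phi(t)=\int\log^-\big|1-|t/\zeta|\big|\,d\mu(\zeta)$. By Fubini's theorem and scaling, $\int_\RR\Phi(t)\,dt/|t|<\infty$. So $h$ is bounded below for small real $t$ outside a set $\mathcal E_\kappa$ of finite logarithmic measure. Take $\kappa_i\uparrow\kappa_0$, and choose $r_i\in(0,1)$ so that $\mathcal E_{\kappa_i}\cap(-r_i,r_i)$ has logarithmic measure at most $2^{-i}$. By \eqref{dh}, the union of these sets can serve as $\mathcal E$.
\end{proof}

The next observation underlies the short time asymptotics of \cite{FMB,PMFB}. Suppose that $\dim\Pi\ge2$, and let $E$ be an edge. Since $\Pi=-\Pi$, there is a linear form $\ell$ with $\ell\le1$ on $\Pi$ and equality exactly on $E$. We call $\ell(k)$ the \emph{level} of $k$.

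\begin{Lemma}\label{edge}
For every $\nu\ge0$, the frequencies of $v_m$ have level at most $m+1$. The part of $v_m$ of level $m+1$ is the $m$-th coefficient of the Euler series with datum $v_E$.
\end{Lemma}

\begin{proof}
Use induction in \eqref{rec}. Levels add in products, and $\nu\Delta v_m$ does not reach level $m+2$.
\end{proof}

If $d=3$, the frequencies of $v_E$ lie in a plane through the origin. The component of the corresponding solution parallel to this plane, which we call the \emph{planar part}, solves the two-dimensional Euler equation. The normal component is a scalar transported by the planar part. In two dimensions the vorticity satisfies
\begin{equation}\label{vort}
\partial_t\hat\omega(k)=-\sum_{k'+k''=k}\frac{k'\wedge k''}{|k'|^2}\,\hat\omega(k')\hat\omega(k'').
\end{equation}

\section{Lower bounds at a nonstationary edge}\label{S3}

Let $p,h\in\RR^2$ be linearly independent. Consider \eqref{vort} with the complex datum
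\begin{equation}\label{datum}
\omega_0=\sum_{m=0}^Jc_me^{i(p+mh)\cdot x},\qquad J\ge1,\quad c_0c_J\ne0 .
\end{equation}
Let $m_0$ be the least $m\ge1$ with $c_m\ne0$, so that $q=p+m_0h$ is the mode next to $p$. We call the end $p$ \emph{nonresonant} if
\begin{equation}\label{nonres}
|q+np|\ne|p|\qquad\text{for }n=0,1,2,\dots
\end{equation}
Put $k_{n,m}=np+mh$. The formal solution is $\sum\Omega_{n,m}t^{n-1}e^{ik_{n,m}\cdot x}$, summed over $n\ge1$ and $0\le m\le Jn$.

\begin{Proposition}\label{main}
If $p$ is nonresonant, then for every $\eta>0$
$$\limsup_{n\to\infty}\ \max_{m\le\eta n}|\Omega_{n,m}|^{1/n}>0 .$$
\end{Proposition}

\begin{Remark}
The proof is by contradiction and uses several lemmas. The generating function of the $\Omega_{n,m}$ defines a steady flow in $\CC^2$. If it has no singularities, then far downstream one can make the velocity exceed that of the basic shear by an arbitrary amount, while moving only a short distance. We show that this excess is nearly constant along streamlines. Followed upstream, all these streamlines meet one compact set, on which the velocity would then be unbounded.
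\end{Remark}

\subsection{The steady equation}

After a similarity of the frequency plane and a substitution $\Omega_{n,m}\to\lambda_1\lambda_2^n\Omega_{n,m}$, we may assume that
$$p=(0,1),\qquad h=a(-1,\gamma),\qquad a>0,\quad\gamma\in\RR,\qquad\Omega_{1,0}=1,$$
and that \eqref{vort} reads
\begin{equation}\label{R}
(n-1)\Omega_{n,m}=a\sum_{\substack{n'+n''=n\\m'+m''=m}}\frac{n'm''-m'n''}{|k_{n',m'}|^2}\,\Omega_{n',m'}\Omega_{n'',m''}.
\end{equation}
Note that $|k_{n,m}|\ge c(n+m)$, that $\Omega_{n,0}=0$ for $n\ge2$, and that $\Omega_{n,m}=0$ for $0<m<m_0$.

\begin{Lemma}\label{coef}
For $m\ge1$ write $\Omega_{j+1,m}=b_{j,m}(am)^j/j!$. Then $|b_{j,m}|\le C^m$, and $b_{j,m_0}$ has a limit $b\neq0$ as $j\to\infty$.
\end{Lemma}

\begin{proof}
With $\xi=m'/m$, equation \eqref{R} becomes
\begin{multline*}
b_{j,m}=(1-|k_{j,m}|^{-2})\,b_{j-1,m}\\
+\sum_{m'=1}^{m-1}\sum_{i=0}^{j-1}\binom{j-1}{i}\xi^i(1-\xi)^{j-1-i}\,\frac{i+1-\xi(j+1)}{|k_{i+1,m'}|^2}\,b_{i,m'}\,b_{j-1-i,m-m'} .
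\end{multline*}
For $m=m_0$ the double sum vanishes. The product $\prod_{j\ge1}(1-|k_{j,m_0}|^{-2})$ converges absolutely, and by \eqref{nonres} no factor is zero. This proves the second assertion.

For the first, let $\phi(r)=A\int_0^r(1+t)^{-3/2}dt\le2A$. We prove by induction on $j$ that
$$|b_{j,m}|\le L^mm^{-2}e^{m\phi(j/m)} .$$
This holds for $j=0$ if $L$ is large. Since $\phi$ is concave, the product of the two exponential weights in each term of the double sum is at most $e^{m\phi((j-1)/m)}$. Put $\mu=\xi(j-1)$. Then $|i+1-\xi(j+1)|\le|i-\mu|+1$ and $1+\mu\ge\frac12(1+j/m)$. We apply Lemma \ref{binom} to the sum over $i$, and use the bounds
$$\sum_{m'}m'^{-2}(m-m')^{-2}\le Cm^{-2},\qquad|k_{j,m}|^{-2}\le C(1+j/m)^{-3/2}.$$
The result is
$$|b_{j,m}|\le L^mm^{-2}e^{m\phi((j-1)/m)}\big(1+C_0(1+j/m)^{-3/2}\big),$$
with $C_0$ independent of $A$ and $L$. Since $m\phi(j/m)-m\phi((j-1)/m)\ge A(1+j/m)^{-3/2}$, the choice $A=C_0$ closes the induction.
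\end{proof}

For the rest of this section $x$ and $y$ are complex scalars. Put $w=e^y$ and $Z=e^{a(\gamma y-x)}$, so that $w^nZ^m=e^{k_{n,m}\cdot(x,y)}$. Define the formal series
\begin{gather*}
F=\sum|k_{n,m}|^{-2}\,\Omega_{n,m}w^nZ^m,\qquad u=(F_y,-F_x),\\
\Psi=\gamma y-x+F,\qquad V=(\Psi_y,-\Psi_x)=(\gamma,1)+u .
\end{gather*}
Then \eqref{R} states that $V\cdot\nabla\Delta F=\Delta F$, which is the pseudo-hydrodynamic equation of \cite{PMFB}. Equivalently, $V\cdot\nabla u-u$ has zero curl. Hence
\begin{equation}\label{steady}
V\cdot\nabla u-u+\nabla P=0,
\end{equation}
where the coefficient of $P$ at the frequency $k$ is $-|k|^{-2}\sum_{i,j}k_ik_j(u_iu_j)_k$. In this formula $k_1,k_2$ are the components of $k$.

\begin{Lemma}\label{tame}
There is $\varepsilon>0$ such that, for $|w|\ge1$ and $|Z|e^{a|w|}\le\varepsilon$, these series converge absolutely and
$$|F-w|+|u_2|\le C/|w|,\qquad|u_1-w|+|P|\le C .$$
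\end{Lemma}

\begin{proof}
By Lemma \ref{coef}, for $m\ge1$ and $l=1,2$,
$$\sum_nn^{-l}|\Omega_{n,m}||w|^n\le C^m|w|^{1-l}e^{am|w|}.$$
The coefficients of $F-w$ and $u_2$ are $O(mn^{-2}|\Omega_{n,m}|)$, and those of $\tilde u=u_1-w$ are $O(n^{-1}|\Omega_{n,m}|)$. This bounds the three series, even when each term is replaced by its modulus.

It follows that $\tilde u^2$, $u_1u_2$ and $u_2^2$ contribute $O(1)$ to $P$. The term $w^2$ contributes nothing, because its frequency has $k_1=0$. In the term $2w\tilde u$, the multiplier $k_1^2/|k|^2=O(m/n)$ allows us to take $l=2$, so this contribution is also $O(1)$.
\end{proof}

\subsection{A family of streamlines}

From now on we assume that Proposition \ref{main} fails for some $\eta$. The terms of $F$ with $m\le\eta n$ then form an entire function of $(w,Z)$. Since $m\le Jn$, Lemma \ref{coef} also gives $|\Omega_{n,m}|\le C_1^n$. So $F$, $u$ and $P$ converge absolutely in
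\begin{equation}\label{dom}
\{(w,Z):\ |Z|<1,\ C_1|w||Z|^\eta<1\}.
\end{equation}
In particular, for some $R_0$ they are holomorphic and satisfy \eqref{steady} in
$$\mathcal U=\{(x,y):\ \Re x>R_0,\ |\Im x|<\Re x,\ |y-\log x|<2\}.$$
For a large real $w_*$, put $y_*=\log w_*$ and $x_*=w_*+\gamma y_*$.

\begin{Lemma}\label{path}
There are $C,s_0>0$ with the following property. For every $M>s_0$ and all sufficiently large $w_*$, there are $\varphi\in(-\pi/4,\pi/4)$ and a smooth function $X:[s_0,M]\to\CC$ such that
\begin{gather}
u_1(x_*-X(s),y_*)=w_*+se^{i\varphi},\qquad e^{a\Re X(s_0)}\le\varepsilon e^{-3a},\label{anchor}\\
|X(s_0)|+\int_{s_0}^s|X'(\sigma)|\,d\sigma\le C(1+s)^{1/4}.\label{length}
\end{gather}
\end{Lemma}

\begin{proof}
At the point $(x_*-X,y_*)$ we have $Z=e^{-aw_*}\zeta$ with $\zeta=e^{aX}$. Let $g(\zeta)$ be the value of $u_1-w_*$ there. By \eqref{dom}, $g$ is holomorphic in a disc whose radius tends to infinity with $w_*$. By Lemma \ref{tame}, $|g|\le C$ for $|\zeta|\le\varepsilon$. Hence $g=\zeta^{m_0}(b_*+O(\zeta))$ near $0$, uniformly in $w_*$, where
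$$b_*=\frac{e^{-am_0w_*}}{am_0}\sum_{n\ge1}\frac{n(n+a\gamma m_0)}{|k_{n,m_0}|^2}\,b_{n-1,m_0}\frac{(am_0w_*)^n}{n!}.$$
By Lemma \ref{coef}, $b_*\to b/(am_0)\ne0$ as $w_*\to\infty$.

So there are $s_0>0$ and $0<\varepsilon_2<\varepsilon_1\le\varepsilon e^{-3a}$, independent of $w_*$, such that $|g|>s_0$ for $|\zeta|=\varepsilon_1$ and $|g|<s_0$ for $|\zeta|\le\varepsilon_2$. By Rouch\'e's theorem, $g$ takes every value of modulus $s_0$ in the annulus $\varepsilon_2\le|\zeta|\le\varepsilon_1$. Let $\zeta(s)$ be the curve given by Lemma \ref{area}, and put $X=a^{-1}\log\zeta$, starting from the principal branch.
\end{proof}

We shall fix a large $R$, then take $M$ arbitrary, and finally take $w_*\ge M$ sufficiently large. \emph{All constants below are independent of $R$, $M$, $w_*$ and $s$.} Let
$$\Gamma=\{x:\ R\le\Re x\le2x_*,\ |\Im x|^2\le\Re x\},\qquad z(s)=(x_*-X(s),\,y_*).$$
The set $\Gamma$ is compact and convex. For large $w_*$ it contains $x_*-X(s)$ for all $s\in[s_0,M]$. Define
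$$\tau(s)=R^{1/8}\int_{s_0}^s\frac{|X'(\sigma)|\,d\sigma}{(R+\sigma)^{1/2}},\qquad r(x,s)=1-\tau(s)-\mathrm{dist}(x,\Gamma).$$
Integrating by parts and using \eqref{length}, we get $\tau\le CR^{-1/8}\le\frac12$. The sets $D_s=\{x:r(x,s)\ge0\}$ are therefore compact convex neighborhoods of $\Gamma$, and they decrease with $s$.

Let $y=Y(x,s)$ be the streamline through $z(s)$, that is, the solution of $dY/dx=V_2/V_1$ through this point. Along it, put
$$U=V_1(x,Y),\qquad\theta=\partial_xY,\qquad P=P(x,Y),\qquad N=|x|+s .$$
A prime on a function of $(x,s)$ denotes $\partial_x$ at fixed $s$. We say that $H_\lambda(s)$ holds if $Y(\cdot,s)$ is holomorphic near $D_s$ and, on $D_s$,
\begin{align}
|Y-\log x|&\le\lambda,&|U-x-se^{i\varphi}|&\le\lambda N/10,\label{H1}\\
|\theta|+r^{1/2}|\theta'|&\le8\lambda|x|^{-1},&|P|+r^{1/2}|P'|&\le\lambda N^2|x|^{-3/2}.\label{H2}
\end{align}
Weights such as $r^{1/2}$ are familiar from proofs of the abstract Cauchy--Kowalevski theorem \cite{Nishida,Caflisch}. Since $|\varphi|<\pi/4$, for $\lambda\le1$ and large $R$ the bound \eqref{H1} implies
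\begin{equation}\label{UN}
N/2\le\Re U\le|U|\le2N .
\end{equation}

\begin{Lemma}\label{start}
If $R$ is large, then $H_{1/2}(s_0)$ holds.
\end{Lemma}

\begin{proof}
Let $\mathrm{dist}(x,\Gamma)\le2$. Put $W=x-\gamma\log x+X(s_0)$, and let $|w-W|\le1$. Then $\Im w=\Im x+O(1)$, so $|w|\le\Re w+1$. With $y=\log w$ we obtain from \eqref{anchor}
$$\log|Z|+a|w|\le a\big(\gamma\log|w/x|+\Re X(s_0)+2\big)\le\log\varepsilon .$$
Thus Lemma \ref{tame} applies at $(x,y)$. It also applies at $z(s_0)$, and gives $\Psi(z(s_0))=X(s_0)+O(1/w_*)$. Therefore
$$\Psi(x,\log w)-\Psi(z(s_0))=w-W+O(R^{-1}\log R).$$
By Rouch\'e's theorem this function has exactly one zero $w(x)$ in the disc $|w-W|<1$, and $w(x)$ is holomorphic. By uniqueness, $w(x_*-X(s_0))=w_*$. So $Y(x,s_0)=\log w(x)$.

On this streamline, Lemma \ref{tame} gives $U=x+O(\log|x|)$, $U\theta=1+O(1/|x|)$ and $P=O(1)$. Cauchy's estimate on unit discs then gives $|\theta|+|\theta'|\le3/|x|$ and $|P|+|P'|\le C$ on $D_{s_0}$. These bounds imply $H_{1/2}(s_0)$.
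\end{proof}

\begin{Lemma}\label{boot}
If $R$ is large and $H_1(s)$ holds for $s_0\le s\le s_1$, then $H_{1/2}(s)$ holds for $s_0\le s\le s_1$.
\end{Lemma}

\begin{proof}
\emph{Estimates along a streamline.} Put
$$B=U(1+\theta^2+2P/U^2)^{1/2}=U\big(1+O(|x|^{-3/2})\big),\qquad T=B-\gamma .$$
Then $B^2=V_1^2+V_2^2+2P$. Along the streamline, $V\cdot\nabla$ acts as $U\,d/dx$. Taking the scalar product of \eqref{steady} with $V$, we obtain Bernoulli's law in the form
\begin{equation}\label{bern}
BB'=U(1+\theta^2)-\gamma-\theta .
\end{equation}
Consequently the function $G=T+\gamma\log T-x$ satisfies
$$G'=\frac{BB'}{T}-1=\frac{U(1+\theta^2)-B-\theta}{T}=O(|x|^{-3/2}).$$
Since $D_s$ is convex, $G$ varies by $O(R^{-1/2})$ over $D_s$.

At $z(s)$, by \eqref{anchor} and $s\le w_*$, we have $T=w_*+se^{i\varphi}+O(1)$ and $\log T=y_*+O(1)$. So $G=se^{i\varphi}+X(s)+O(1)$ at this point, and hence on all of $D_s$. By \eqref{length},
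$$U-x-se^{i\varphi}=O\big(N^{1/4}+N|x|^{-3/2}\big)=O(NR^{-3/4}).$$
This is the required bound on $U$. We also have $BB'=UU'(1+\theta^2)+U^2\theta\theta'+P'$. Together with \eqref{bern} and \eqref{H2}, this gives
\begin{equation}\label{Uprime}
|U'|\le CN|x|^{-1}r^{-1/2}.
\end{equation}

\emph{Estimates across streamlines.} Differentiating $\Psi(x,Y(x,s))=\Psi(z(s))$ in $s$, we find
$$U\,\partial_sY=f(s):=V_2(z(s))\,X'(s).$$
At $z(s)$ we have $|V_2|=|U\theta|\le CN/|x|\le C$. Since $N^2\ge|x|(R+s)/2$, it follows that
\begin{equation}\label{fN}
|f|/N\le CR^{-1/8}\,|x|^{-1/2}\,\tau'(s).
\end{equation}
The second component of \eqref{steady} reads $P_y=u_2-Uu_2'$, where $u_2=U\theta-1$. Hence
$$\partial_sY=\frac fU,\qquad\partial_s\theta=-\frac{fU'}{U^2},\qquad\partial_sP=f\Big(\theta-\frac1U-(U\theta)'\Big).$$
From \eqref{H2}, \eqref{Uprime} and \eqref{fN} we obtain, where $r>0$,
\begin{equation}\label{ds}
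|\partial_sY|+|x|\,|\partial_s\theta|+\frac{|x|^{3/2}}{N^2}|\partial_sP|\le CR^{-1/8}\,\tau'(s)\,r^{-1/2}.
\end{equation}
Cauchy's estimate on a disc of radius $r/2$ gives the same bounds for $\partial_s\theta'$ and $\partial_sP'$, with $r^{-3/2}$ in place of $r^{-1/2}$.

Now integrate from $s_0$ to $s$, with $x$ fixed in the interior of $D_s$. The weight $N$ increases with $s$, and $\partial_sr=-\tau'$, so that
$$\int_{s_0}^s\tau'r^{-1/2}\,d\sigma\le2,\qquad\int_{s_0}^s\tau'r^{-3/2}\,d\sigma\le2r(x,s)^{-1/2}.$$
With the initial bounds from the proof of Lemma \ref{start}, this yields
\begin{gather*}
|Y-\log x|\le CR^{-1/8},\qquad|\theta|+r^{1/2}|\theta'|\le(3+CR^{-1/8})|x|^{-1},\\
|P|+r^{1/2}|P'|\le CR^{-1/8}N^2|x|^{-3/2}.
\end{gather*}
For large $R$ these are the remaining inequalities of $H_{1/2}(s)$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{main}.}
Fix $R$ so large that Lemmas \ref{start} and \ref{boot} hold. Consider the set of $s_1\in[s_0,M]$ such that $H_{1/2}(s)$ holds for all $s\in[s_0,s_1]$. It contains $s_0$.

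This set is closed. Indeed, by \eqref{H1} and \eqref{UN}, the graphs over $D_s$ stay in a compact subset of $\mathcal U\cap\{V_1\ne0\}$. As solutions of $dY/dx=V_2/V_1$, they extend a fixed distance beyond $D_s$ with a uniform bound, and we can pass to the limit. The set is also relatively open. Indeed, $D_{s_1}$ is compact and convex, so continuous dependence on the initial point gives $H_1(s)$ for $s$ slightly larger than $s_1$, and Lemma \ref{boot} applies.

Hence $H_{1/2}(M)$ holds. Taking $x=R$ in \eqref{H1} and \eqref{UN}, we find
$$\max_{|y-\log R|\le1}|V_1(R,y)|\ge M/2 .$$
The left side is finite and independent of $M$, while $M$ is arbitrary. This is a contradiction. \qed

\section{Lower bounds at a stationary edge}\label{S4}

Two modes $p,q$ of equal length form a stationary planar flow. Perturbations of this flow at the frequencies $\alpha p+\beta q$ lead to the recurrence
\begin{equation}\label{lin}
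(n+1)f(\alpha,\beta)=\beta\,(\chi f)(\alpha-1,\beta)+\alpha\,(\chi f)(\alpha,\beta-1),\qquad\alpha+\beta=\sigma+n+1 .
\end{equation}
Here $0<\sigma\le1$, the point $(\alpha,\beta)$ runs over a coset of $\ZZ^2$, and $f=0$ unless $\alpha,\beta\ge0$. The function $\chi$ is real and tends to $1$ as $\alpha+\beta\to\infty$. We write $f_n(\beta)=f(\sigma+n-\beta,\beta)$. The proof below uses the classical fact that averaging does not increase the number of sign changes \cite{Karlin}.

\begin{Lemma}\label{linear}
Suppose that, for all $n\ge1$, \eqref{lin} holds and $f_n$ is real and not identically zero. Then for every $\eta\in(0,1/4)$ there is $c>0$ such that $\max_{\beta\le\eta n}|f_n(\beta)|\ge c^n$ for all large $n$.
\end{Lemma}

\begin{proof}
Choose $n_0\ge1$ so that $\chi\ge1/2$ for $\alpha+\beta\ge n_0$. For $n\ge n_0$, put $g=(\chi f)_n$ and $\lambda(\beta)=\beta/(\sigma+n+1)$. Then
$$f_{n+1}=\frac{\sigma+n+1}{n+1}\,\tilde g,\qquad\tilde g(\beta)=\lambda(\beta)g(\beta)+(1-\lambda(\beta))g(\beta-1).$$
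For $0\le\beta\le\sigma+n+1$, the numbers $\tilde g(\beta)$ are the values of the piecewise linear interpolant of $g$ at an increasing sequence of points. So the number of sign changes of $f_n$ does not increase for $n\ge n_0$. Let $Q$ be a bound for it. Enlarge $n_0$ so that $(\eta n-1-Q)/(n+2)\ge\eta/2$ for $n\ge n_0$.

Fix a large $n_1$, and let $n_0\le n<n_1$. Let $G=|g(\beta)|$ be the maximum of $|g|$ on $[0,\eta n_1]$. We claim that the maximum of $|\tilde g|$ on this interval is at least $c_1G$, where $c_1=(\eta/4)^{Q+1}$. We may assume $G>0$.

If $\lambda(\beta)\ge3/4$, then $|\tilde g(\beta)|\ge G/2$. If $\beta+1\le\eta n_1$ and $\lambda(\beta+1)\le1/4$, then $|\tilde g(\beta+1)|\ge G/2$. In the remaining case $\beta+1>\eta n$, and so
$$\eta/2\le\lambda(\beta-i)\le3/4\qquad\text{for }0\le i\le Q .$$
Suppose that $|\tilde g(\beta-i)|<c_1G$ for all these $i$. We solve the formula for $\tilde g(\beta-i)$ for $g(\beta-i-1)$. By induction, $g(\beta-i-1)$ has the sign opposite to that of $g(\beta-i)$, and its modulus is at least $(\eta/4)^{i+1}G$. Then $g$ has $Q+1$ sign changes, which is impossible. This proves the claim.

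Iterating the claim, we obtain
$$\max_{\beta\le\eta n_1}|f_{n_1}|\ge(c_1/2)^{n_1-n_0}\max_{\beta\le\eta n_1}|f_{n_0}|.$$
For large $n_1$ the last maximum is a fixed positive number.
\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T2}}\label{S5}

Suppose that the planar part of $v_E$ has the form \eqref{datum}, with a nonresonant end $p$. For $m\le\eta n$ we have $|k_{n,m}|\ge n(|p|-\eta|h|)$. So Lemma \ref{edge} and Proposition \ref{main} show that
\begin{equation}\label{goal}
(L_\kappa)\ \text{ holds for every }\kappa<|p| .
\end{equation}
A simple sufficient condition for \eqref{nonres} is
\begin{equation}\label{acute}
|q|<|p|\quad\text{and}\quad p\cdot q\ge0 .
\end{equation}

\noindent{\bf Proof of Theorem \ref{T1}.}
An unordered pair $\{k',k''\}$ enters \eqref{vort} with the coefficient $-(k'\wedge k'')(|k'|^{-2}-|k''|^{-2})$. This proves the first assertion. In all other cases $\Pi$ is a polygon, and some point of $S$ has modulus less than $K$. By Lemma \ref{upper} and Proposition \ref{transfer}, it suffices to prove \eqref{goal} for some $p$ with $|p|=K$. Note that the points of $S$ of modulus $K$ are vertices of $\Pi$.

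\emph{Case 1: some point of $S\cap\partial\Pi$ has modulus less than $K$.}
This point lies on an arc of $\partial\Pi$ between two consecutive points $p,p'\in S$ of modulus $K$. Since $S=-S$, the arc subtends an angle of at most $\pi$ at the origin. Let $q$ and $q'$ be the points of $S$ on the arc next to $p$ and $p'$ respectively; they may coincide. Both have modulus less than $K$. One of the angles between $p$ and $q$ and between $q'$ and $p'$ is at most $\pi/2$, say the first. Then \eqref{acute} holds on the edge containing $p$ and $q$, and \eqref{goal} follows.

\emph{Case 2: all points of $S\cap\partial\Pi$ have modulus $K$.}
The nonempty set $S'=\{k\in S:|k|<K\}$ now lies in the interior of $\Pi$. Let $\sigma\in(0,1)$ be minimal with $S'\subset\sigma\Pi$. Pick $k_0\in S'\cap\sigma\,\partial\Pi$ and an edge $E=[p,q]$ with $k_0=\alpha_0p+\beta_0q\in\sigma E$. We can arrange that
\begin{equation}\label{chain}
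\beta_0>0\qquad\text{and}\qquad|k_0+np|>K\ \text{ for all }n\ge1 .
\end{equation}
Indeed, if $\alpha_0,\beta_0>0$, label the ends so that $\alpha_0\ge\beta_0$. Then \eqref{chain} follows from the identities
$$4|\alpha p+\beta q|^2=(\alpha+\beta)^2|p+q|^2+(\alpha-\beta)^2|p-q|^2,\qquad4K^2=|p+q|^2+|p-q|^2 .$$
Otherwise $k_0=\sigma q$ for a vertex $q$. The two edges at $q$ together subtend an angle of at most $\pi$. We choose one with $p\cdot q\ge0$, and again \eqref{chain} holds.

Write $\omega=\omega_K+\tilde\omega$, where $\omega_K$ is the part of $\omega_0$ on the circle $|k|=K$. It is stationary. We claim that the coefficient of $t^n$ in $\tilde\omega$ has level at most $\sigma+n$. This holds for $n=0$. In the equation for the coefficient of $t^{n+1}$, the terms quadratic in $\tilde\omega$ have level at most $2\sigma+n<\sigma+n+1$. The linear terms have level at most $\sigma+n+1$, and they reach this level only through the modes $p$ and $q$ of $\omega_K$. This proves the claim, and gives a closed recurrence at the top level.

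For $(\alpha,\beta)\in(\alpha_0,\beta_0)+\ZZ^2$ with $\alpha+\beta=\sigma+n$, write the coefficient of $t^ne^{i(\alpha p+\beta q)\cdot x}$ in $\tilde\omega$ as $\hat\omega_0(k_0)A_p^{\alpha-\alpha_0}A_q^{\beta-\beta_0}f(\alpha,\beta)$, where
$$A_p=-(p\wedge q)K^{-2}\hat\omega_0(p),\qquad A_q=(p\wedge q)K^{-2}\hat\omega_0(q).$$
Then $f$ satisfies \eqref{lin} with $\chi=1-K^2/|\alpha p+\beta q|^2$. The points of $S'$ of level $\sigma$ lie on $\sigma E$. Since $\sigma<1$, only $k_0$ among them belongs to our coset. So $f_0$ is the indicator function of $\beta_0$, and $f$ is real and supported in $\alpha,\beta\ge0$. By \eqref{chain} and $|k_0|<K$, we have $f(\alpha_0+n,\beta_0)\ne0$ for every $n$. Thus Lemma \ref{linear} applies. For $\beta\le\eta n$ we have $|\alpha p+\beta q|\ge n(|p|-\eta|p-q|)$, and \eqref{goal} follows. \qed

\begin{Lemma}\label{ends}
Unless the datum \eqref{datum} consists of exactly two modes of equal length, one of its two ends is nonresonant.
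\end{Lemma}

\begin{proof}
Call the ends $p$ and $p'$, with $|p|\ge|p'|$. The mode $q$ next to $p$ then satisfies $|q|<|p|$. If $p$ is resonant, \eqref{nonres} can fail only for $n=1$, and so $2p\cdot q=-|q|^2<0$.

If $q=p'$, then $|p+np'|^2=|p|^2+(n^2-n)|p'|^2>|p'|^2$ for all $n\ge0$, so $p'$ is nonresonant. Otherwise the mode $q'$ next to $p'$ lies in $[q,p')$. Since $p\cdot q<0$, the point of the line nearest to the origin lies between $p$ and $q$. Therefore $|q'|<|p'|$ and $p'\cdot q'>0$, which is \eqref{acute} for the end $p'$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T2}.}
By Lemma \ref{upper} and Proposition \ref{transfer}, it suffices to prove \eqref{goal} for one of the two ends of $E$. The first two conditions in \eqref{active} say that both $p$ and $q$ occur in the planar part of $v_E$. By Lemma \ref{ends} we are done, unless the planar part consists of these two modes and $|p|=|q|$.

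In that case the planar part is stationary. The normal component $\vartheta$ then satisfies, at $k=\alpha p+\beta q$,
$$\partial_t\hat\vartheta(k)=\beta A_p\,\hat\vartheta(k-p)+\alpha A_q\,\hat\vartheta(k-q),$$
where $A_p=-i\hat v_0(p)\cdot q$ and $A_q=-i\hat v_0(q)\cdot p$ are nonzero. Removing powers of $A_p$ and $A_q$ as before, we obtain \eqref{lin} on each coset, with $\sigma=1$ and $\chi=1$. By the third condition in \eqref{active}, $f_1\ne0$ on some coset. If this coset is $\ZZ^2$, then $f_1$ is supported at $(\alpha,\beta)=(1,1)$. On any other coset, $f_0$ is supported at a single point with $\alpha,\beta>0$. In both cases, after division by a constant, the $f_n$ with $n\ge1$ are nonnegative and not identically zero. Lemma \ref{linear} gives \eqref{goal}.

For the Taylor--Green vortex, $\hat v_0(k)=(k_1,-k_2,0)/(8i)$ for $k\in\{\pm1\}^3$. Take $p=(1,1,1)$ and $q=(-1,1,1)$. Then $A_p=A_q=1/4$. The scalar $\vartheta=v\cdot(0,-1,1)$ has the coefficient $1/(8i)$ at both $p$ and $q$, so \eqref{active} holds. When $\sigma=\chi=1$, the recurrence \eqref{lin} preserves $\sum_\beta f_n(\beta)$. Therefore
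$$\sum_{k\in(n+1)E}\hat v_n(k)\cdot(0,-1,1)=\frac{4^{-n}}{4i},$$
and $\rho(0)\le4$.

For the Kida--Pelz flow, $S$ consists of the permutations of $(\pm3,\pm1,\pm1)$. Take $p=(3,1,1)$ and $q=(3,-1,1)$. Then $8i\hat v_0(p)=(0,-1,1)$ and $8i\hat v_0(q)=(0,1,1)$, so $A_p=A_q=-1/4$. The scalar $\vartheta=v\cdot(-1,0,3)$ has the coefficient $3/(8i)$ at both ends, and again \eqref{active} holds. In both examples $|p|=|q|=K$, which gives (iii). \qed

\section{Divergence for $\nu>0$ and proof of Theorem \ref{T3}}

The coefficients bounded below in \S\ref{S5} do not depend on $\nu$. This is Lemma \ref{edge}, except in Case 2 of Theorem \ref{T1}. In that case the same count of levels applies, with $\omega_K$ replaced by the exact solution $e^{-\nu K^2t}\omega_K$. Hence $\rho(\nu)<\infty$ for every $\nu$.

By \eqref{rec}, $\hat v_m(k)$ is a polynomial in $\nu$ of degree at most $m$. Its coefficient of $\nu^l$ is homogeneous of degree $m+1-l$ in $v_0$.

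\begin{Lemma}\label{big}
Under the hypotheses of Theorem \ref{T3}, there are $c>0$ and $k_n\in\ZZ^d$ such that, for large $n$, the coefficient of $\nu^{2n}$ in $\hat v_{3n}(k_n)$ has modulus at least $(cn)^n$.
\end{Lemma}

\begin{proof}
We take $k_n=k_0+np$, and follow one scalar quantity, chosen according to the cases of \S\ref{S5}.
\begin{enumerate}
\item[(a)] At a nonresonant end $p$, $k_0$ is the mode next to $p$, and the scalar is the planar vorticity.
\item[(b)] In Case 2 of Theorem \ref{T1}, $k_0$ and $p$ are as in \eqref{chain}, and the scalar is the vorticity.
\item[(c)] In the remaining case of Theorem \ref{T2}, the scalar is $\vartheta$. We take $k_0=q$ if the chosen coset is $\ZZ^2$, and otherwise $k_0$ is the point of that coset on $E$.
\end{enumerate}
Let $\phi_n(t)$ be the part of the Fourier coefficient of this scalar at $k_n$ that is homogeneous of degree $n+1$ in $v_0$. The counts of levels made above apply with the terms of degree $n+1$ in place of the coefficient of $t^n$. They show that $\phi_n$ is driven only by the interaction of $p$ with $k_{n-1}$. Thus, for $n\ge1$,
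$$\phi_n'+\nu|k_n|^2\phi_n=a_ne^{-\nu|p|^2t}\phi_{n-1},\qquad\phi_n(0)=0 .$$
Here we set $\phi_0=e^{-\nu|k_0|^2t}$ and absorb the initial amplitudes into $a_1$. For $n\ge2$, the number $a_n$ is a fixed nonzero multiple of $1-|p|^2/|k_{n-1}|^2$ in cases (a) and (b), and is a nonzero constant in case (c). By \eqref{nonres}, \eqref{chain} and $f_1\ne0$ respectively, $\inf_{n\ge1}|a_n|>0$.

Fix $n$ and put $\lambda_j=|k_j|^2+(n-j)|p|^2$. The functions $\psi_j=e^{-\nu(n-j)|p|^2t}\phi_j$ satisfy $\psi_j'+\nu\lambda_j\psi_j=a_j\psi_{j-1}$, with $\psi_0=e^{-\nu\lambda_0t}$. Therefore
$$\phi_n(t)=a_1\cdots a_n\sum_{l\ge0}\frac{(-\nu)^l\,t^{n+l}}{(n+l)!}\sum_{l_0+\dots+l_n=l}\lambda_0^{l_0}\cdots\lambda_n^{l_n}.$$
The coefficient of $\nu^{2n}t^{3n}$ has modulus at least $|a_1\cdots a_n|\,|k_n|^{4n}/(3n)!$. Since $|k_n|\sim n|p|$, and passing from the scalar to $\hat v$ costs at most a factor $C|k_n|$, the lemma follows.
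\end{proof}

\noindent{\bf Proof of Theorem \ref{T3}.}
The set of $\nu\ge0$ with $\rho(\nu)>0$ is the union of the compact sets
$$\mathcal N_j=\{\nu\in[0,j]:\ \|v_m\|\le j^{m+1}\text{ for all }m\},\qquad j=1,2,\dots$$
Suppose that some $\mathcal N_j$ is not polar. By Bernstein's lemma \cite[\S5.5]{Ransford}, there is $C$ such that
$$\max_{|\nu|\le1}|Q(\nu)|\le C^m\max_{\mathcal N_j}|Q|$$
for every polynomial $Q$ of degree at most $m$. By Cauchy's estimate, all coefficients of $\hat v_m(k)$ are then $O((Cj)^m)$, uniformly in $k$. This contradicts Lemma \ref{big}. So every $\mathcal N_j$ is polar, and so is their union. \qed

\section{Appendix}

\subsection{A binomial inequality}

\begin{Lemma}\label{binom}
If $i$ is a binomial random variable with mean $\mu$, then
$$\mathbb E\,\frac{|i-\mu|+1}{(i+1)^2}\le C(1+\mu)^{-3/2},$$
with an absolute constant $C$.
\end{Lemma}

\begin{proof}
We have $\mathbb E(|i-\mu|+1)^2\le2(1+\mu)$. Shifting the index in the binomial sum gives $\mathbb E[(i+1)(i+2)(i+3)(i+4)]^{-1}\le\mu^{-4}$. Hence $\mathbb E(i+1)^{-4}\le\min(1,24\mu^{-4})$. Now apply the Cauchy--Schwarz inequality.
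\end{proof}

\subsection{Lifting a ray}

The following is a quantitative form of the length--area argument behind Gross's star theorem \cite{Nevanlinna}. No bound on the growth of $g$ is assumed.

\begin{Lemma}\label{area}
Let $0<\varepsilon_2<\varepsilon_1$ and $s_0>0$. There is a constant $C$, and for each $M>s_0$ a radius $r_M$, with the following property. Let $g$ be holomorphic for $|\zeta|<r_M$, and suppose that $g$ takes every value of modulus $s_0$ in the annulus $\varepsilon_2\le|\zeta|\le\varepsilon_1$. Then there are $\varphi\in(-\pi/4,\pi/4)$ and a smooth curve $\zeta(s)\ne0$, $s_0\le s\le M$, starting in this annulus, such that
$$g(\zeta(s))=se^{i\varphi},\qquad\int_{s_0}^s|\zeta'/\zeta|\,d\sigma\le C(1+s)^{1/4}.$$
\end{Lemma}

\begin{proof}
The density $\mu(\zeta)=|\zeta|^{-1}(1+|\log|\zeta||)^{-1}$ satisfies $\int_\CC\mu^2\,dA=4\pi$. By the change of variables formula,
$$\int_{-\pi/4}^{\pi/4}\bigg(\int_0^\infty\sum_{g(\zeta)=se^{i\varphi}}\frac{\mu(\zeta)^2}{|g'(\zeta)|^2}\,s\,ds\bigg)d\varphi\le4\pi .$$
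So the inner integral is at most $9$ for a set of $\varphi$ of positive measure. The critical values of $g$ are countable, so we can choose such a $\varphi$ for which the open ray of argument $\varphi$ contains none of them.

Start from a point of the annulus where $g=s_0e^{i\varphi}$, and lift the ray by the inverse function theorem. As long as the lift exists, $|\zeta'|=1/|g'(\zeta)|$, and the Cauchy--Schwarz inequality gives
$$\int_{s_0}^s\mu(\zeta)|\zeta'|\,d\sigma\le L(s):=3\sqrt{\log(s/s_0)}.$$
It follows that $1+|\log|\zeta||\le Ce^{L(s)}$ on $[s_0,s]$. Hence
$$\int_{s_0}^s|\zeta'/\zeta|\,d\sigma\le CL(s)e^{L(s)}\le C'(1+s)^{1/4}.$$
If $r_M$ is large, then for $s\le M$ the lift has finite length and stays in a compact subset of $0<|\zeta|<r_M$. It meets no critical point, so it continues up to $s=M$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} C. Bardos and S. Benachour, Domaine d'analycit\'e des solutions de l'\'equation d'Euler dans un ouvert de $\RR^n$, Ann. Scuola Norm. Sup. Pisa 4 (1977), 647--687.

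\bibitem{BBZ} C. Bardos, S. Benachour and M. Zerner, Analyticit\'e des solutions p\'eriodiques de l'\'equation d'Euler en deux dimensions, C. R. Acad. Sci. Paris 282 (1976), 995--998.

\bibitem{BFPRT} C. Bardos, U. Frisch, W. Pauls, S. S. Ray and E. S. Titi, Entire solutions of hydrodynamical equations with exponential dissipation, Comm. Math. Phys. 293 (2010), 519--543.

\bibitem{BMONMF} M. E. Brachet, D. I. Meiron, S. A. Orszag, B. G. Nickel, R. H. Morf and U. Frisch, Small-scale structure of the Taylor--Green vortex, J. Fluid Mech. 130 (1983), 411--452.

\bibitem{Caflisch} R. E. Caflisch, A simplified version of the abstract Cauchy--Kowalewski theorem with weak singularities, Bull. Amer. Math. Soc. 23 (1990), 495--500.

\bibitem{CLNZ} K. Chen, H. Li, Q.-H. Nguyen and P. Zhang, Failure of analyticity-radius growth in energy-canceling fluid models, arXiv:2609.05023.

\bibitem{CLT1} O. Costin, G. Luo and S. Tanveer, Divergent expansion, Borel summability and three-dimensional Navier--Stokes equation, Phil. Trans. R. Soc. A 366 (2008), 2775--2788.

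\bibitem{CLT2} O. Costin, G. Luo and S. Tanveer, Integral formulation of 3-D Navier--Stokes and longer time existence of smooth solutions, arXiv:0808.3721.

\bibitem{CT} O. Costin and S. Tanveer, Borel summability of Navier--Stokes equation in $\RR^3$ and small time existence, arXiv:math/0612063.

\bibitem{EHS} T. Elgindi, W. Hu and V. \v Sver\'ak, On 2d incompressible Euler equations with partial damping, Comm. Math. Phys. 355 (2017), 145--159.

\bibitem{FMB} U. Frisch, T. Matsumoto and J. Bec, Singularities of Euler flow? Not out of the blue!, J. Stat. Phys. 113 (2003), 761--781.

\bibitem{Karlin} S. Karlin, Total Positivity, Stanford University Press, 1968.

\bibitem{KY} N. Kishimoto and T. Yoneda, Characterization of three-dimensional Euler flows supported on finitely many Fourier modes, arXiv:2110.08039.

\bibitem{Lelong} P. Lelong, On a problem of M. A. Zorn, Proc. Amer. Math. Soc. 2 (1951), 11--19.

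\bibitem{LO} C. D. Levermore and M. Oliver, Analyticity of solutions for a generalized Euler equation, J. Differential Equations 133 (1997), 321--339.

\bibitem{LS} D. Li and Ya. G. Sinai, Blow ups of complex solutions of the 3D Navier--Stokes system and renormalization group method, J. Eur. Math. Soc. 10 (2008), 267--313.

\bibitem{MBF} T. Matsumoto, J. Bec and U. Frisch, The analytic structure of 2D Euler flow at short times, Fluid Dyn. Res. 36 (2005), 221--237.

\bibitem{MOF} R. H. Morf, S. A. Orszag and U. Frisch, Spontaneous singularity in three-dimensional inviscid, incompressible flow, Phys. Rev. Lett. 44 (1980), 572--575.

\bibitem{Nevanlinna} R. Nevanlinna, Analytic Functions, Springer, 1970.

\bibitem{Nishida} T. Nishida, A note on a theorem of Nirenberg, J. Differential Geom. 12 (1977), 629--633.

\bibitem{Pauls} W. Pauls, On complex singularities of the 2D Euler equation at short times, arXiv:0903.3161.

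\bibitem{PM} W. Pauls and T. Matsumoto, Lagrangian singularities of steady two-dimensional flow, Geophys. Astrophys. Fluid Dyn. 99 (2005), 61--75.

\bibitem{PMFB} W. Pauls, T. Matsumoto, U. Frisch and J. Bec, Nature of complex singularities for the 2D Euler equation, Physica D 219 (2006), 40--59.

\bibitem{Ransford} T. Ransford, Potential Theory in the Complex Plane, Cambridge University Press, 1995.

\bibitem{SSF} C. Sulem, P.-L. Sulem and H. Frisch, Tracing complex singularities with spectral methods, J. Comput. Phys. 50 (1983), 138--161.

\bibitem{TS} S. Tanveer and C. G. Speziale, Singularities of the Euler equation and hydrodynamic stability, Phys. Fluids A 5 (1993), 1456--1465.

\bibitem{TG} G. I. Taylor and A. E. Green, Mechanism of the production of small eddies from large ones, Proc. Roy. Soc. London A 158 (1937), 499--521.

\end{thebibliography}

\end{document}
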